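# Time Reversal without Real Structure in Simple Nuclear C\*-Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a simple, separable, unital, nuclear C\*-algebra which is isomorphic to its opposite, but which is not Morita equivalent to the complexification of any real C\*-algebra. It is an AH algebra with a unique trace. It carries a time reversal symmetry $T$ with $T^2=(-1)^F$, where $(-1)^F$ is asymptotically inner and lies in a circle action. Hence $T$ is an involution both up to homotopy and up to approximate unitary equivalence, and the obstruction is of a higher kind than in Jones' example of a $\mathrm{II}_1$ factor. We combine time reversal with reflections of an auxiliary manifold, which resembles the use of spacetime reflections by Müller and Stehouwer. This leads to a selection rule modulo four which every real form would have to obey.

**Contents.** 1. Introduction. 2. A simple algebra with time reversal symmetry. 3. A characteristic number for families. 4. Involutions and their action on K-theory. 5. Reflections and the obstruction to real forms. A. Real K-theory.

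## 1 Introduction

A *real form* of a complex C\*-algebra $A$ is a real C\*-algebra $B$ with $B\otimes_{\mathbb R}\mathbb C\cong A$. Equivalently, it is given by an antilinear \*-automorphism $\alpha$ with $\alpha^2=\mathrm{id}$. Composition with $*$ identifies antilinear automorphisms with isomorphisms $A\cong A^{\mathrm{op}}$. The existence problem for real forms, surveyed in [Ros16], therefore has two parts. One first needs an isomorphism with the opposite algebra, and then one has to make it an involution.

This paper is about the second part. We show that it can be obstructed for simple separable nuclear C\*-algebras, even if one is allowed to pass to a Morita equivalent algebra.

### 1.1 Opposite algebras and real forms

Most earlier work concerns the first part. Connes found a factor which is not isomorphic to its opposite [Con75]. Simple separable C\*-algebras with this property were constructed by Phillips [Phi04], and exact ones by Phillips and Viola [PV13]. These are not nuclear. Related results for nuclear algebras include the equivariant examples of [DHP16] and the nonseparable consistency result of [FH16].

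The closest precedent for the second part is due to Jones [Jon80]. He constructed a $\mathrm{II}_1$ factor which is isomorphic to its opposite but has no involutive antiautomorphism. His factor is not amenable, and the amenable $\mathrm{II}_1$ factor has exactly one real form up to isomorphism [Stø80]. Among nuclear C\*-algebras, the real forms of Kirchberg algebras satisfying the UCT are classified by K-theory [BRS11]. There are also Azumaya algebras of period two without an involution of the first kind [AFW19], but these acquire one after a Morita equivalence.

This leaves the following question, which to our knowledge has not been answered before:

*Does a simple separable nuclear C\*-algebra which is isomorphic to its opposite have a real form, at least up to Morita equivalence?*

### 1.2 Time reversal and fermion parity

Our language for symmetries comes from the classification of low dimensional topological field theories by Müller and Stehouwer [MS23]. They describe symmetries by a *fermionic group* $G$. This is a $\mathbb Z_2$-graded group, whose odd elements act antilinearly, with a central even element $(-1)^F$ of square one. In their work a time reversing symmetry always comes combined with a reflection of spacetime, through the group $(\mathrm{Pin}^+_d\otimes G)_0$. Signs arising from the reflections can then be exchanged for fermion parity, and this makes the homotopy fixed points computable. In dimension one the exchange replaces $G$ by its opposite fermionic group, which turns $T^2=1$ into $T^2=(-1)^F$ [MS23, Sections 3.3 and 4.3].

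The fermionic group acting on our algebra is that of symmetry class AII,
$$\mathrm{Pin}^-_2=\langle U(1),T \mid TzT^{-1}=\bar z,\ T^2=-1\in U(1)\rangle ,\qquad (-1)^F=-1 .$$
Its group of components is $\mathbb Z_2$, but no odd element is an involution. This is recorded by the non-trivial associator in $H^3(\mathbb Z_2;\mathbb Z_-)$ of its fundamental 2-group [MS23, Section 3.4]. We build an algebra whose other automorphisms cannot repair this defect.

### 1.3 Main result

**Theorem 1.1 (Theorem 5.5).** *There is a simple, separable, unital AH algebra $A$ with a unique tracial state which has the following properties.*

1. *The group $\mathrm{Pin}_2^-$ acts continuously on $A$. The element $T$ acts antilinearly and $U(1)$ acts by asymptotically inner automorphisms. In particular $A\cong A^{\mathrm{op}}$.*
2. *No C\*-algebra Morita equivalent to $A$ has a real form.*

By the first part, $T$ acts as an involution on every invariant which does not distinguish homotopic automorphisms, or approximately unitarily equivalent ones. This includes total K-theory, traces and the Cuntz semigroup. So the obstruction cannot be read off from the order of the symmetry on such an invariant. The theorem is also sharp: if the square of an antilinear automorphism is inner, then $M_2(A)$ does have a real form (Remark 5.6).

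### 1.4 Homotopy fixed points and structure of the proof

The algebra is a variant of Villadsen's construction of the second type [Vil99]. Other recent applications of constructions of this kind are [ELN26, Tom26]. The proof has the following steps.

- In Section 2 we construct $A$. The connecting maps are twisted by vector bundles, infinitely many of which are quaternionic.
- In Section 3 we compare the space of projections with the K-theory space of $A$. Their first difference is an integer $Z(Y,\zeta)$, defined for families $\zeta$ of K-theory classes over closed $14$-manifolds $Y$.
- In Section 4 we assume that an antilinear involution $\alpha$ exists and determine its action on K-theory. The passage to the opposite fermionic group turns $\alpha$ into an automorphism of a cohomology ring. That symmetries of K-theory need not lift to a simple AH algebra was shown, by a different method, in [HP19].
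- In Section 5 we combine $\alpha$ with $q$ reflections of $Y$. A product of $q$ orthogonal reflections squares to $(-1)^{\binom q2}$ in $\mathrm{Pin}^+$. We show that this sign is the same for all equivariant families with a given fibre and odd $Z$. The model is the distinction between even and odd involutions of spin manifolds [AB68].
- The quaternionic bundles then force three elements of $\mathbb F_2$ to be pairwise different, which is absurd.

### 1.5 Outlook

Two questions are left open. The number $Z$ measures an unstable phenomenon, so the argument says nothing about $\mathcal Z$-stable algebras. We also do not decide whether a simple nuclear unital algebra can have an antilinear automorphism with inner square without itself having a real form.

**Conventions.** We write $\mathrm i$ for the imaginary unit, $\mathbb K$ for the compact operators and $c$ for the total Chern class. Pullbacks along projections are suppressed. For $a\geq1$ we identify $K_a(A)$ with the kernel of $K_0(C(S^a)\otimes A)\to K_0(A)$. The Bott isomorphism is $\beta\colon K_a\to K_{a+2}$. An antilinear automorphism $\alpha$ acts pointwise on $C(Y)\otimes A$. Since it conjugates the Hopf bundle, it satisfies $\alpha_*\beta=-\beta\alpha_*$. Throughout, $s=14$.

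## 2 A simple algebra with time reversal symmetry

In this section we construct the algebra and its symmetries, and set up notation for its K-theory.

### 2.1 The inductive system

Put $Q=S^3\times S^3$ and
$$X_0=S^2\times S^2\times S^2\times Q\times Q .$$
Let $f$ be the involution which exchanges the two copies of $Q$ and is the identity on the 2-spheres. Let $u_1,u_2,u_3\in H^2(X_0;\mathbb Z)$ be the generators of the 2-spheres.

For $i<j$ let $W_{ij}$ be the pullback of the quaternionic Hopf bundle along $X_0\to S^2\times S^2\to S^4$, using the $i$-th and $j$-th sphere. It has complex rank two and $c(W_{ij})=1\pm u_iu_j$. We also fix nonzero Hermitian bundles $F_1,\dots,F_l$ which generate $K^0(X_0)$, with $F_1$ the trivial line bundle.

We define manifolds $X_n$ with involution $f$, and Hermitian bundles $E_n\to X_n$ of rank $r_n$. The bundle $E_0$ is trivial of rank $r_0=15$. At stage $n$ we use a bundle $W_n\to X_n$ and a three element set $S_n\subset X_n$, both specified below, and put
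$$k_n=3r_n\operatorname{rk}W_n,\qquad X_{n+1}=X_n\times\mathbb{CP}^{k_n},\qquad E_{n+1}=E_n\oplus\bigoplus_{p\in S_n}E_n|_p\otimes W_n\otimes L_n .$$
Here $L_n$ is the hyperplane bundle of the new factor, and we write $h_n=c_1(L_n)$. The involution $f$ acts on the new factor by complex conjugation.

The bundles $W_n$ run periodically through the following list of $l+4$ entries:

- (a) $F_j\oplus\overline{f^*F_j}$ for $j=1,\dots,l$;
- (b) $(L_0\otimes\dots\otimes L_{n-1})^{\oplus2}$;
- (c) $W_{12}$, $W_{13}$ and $W_{23}$.

We take $S_n=\{o_n,p_n,f(p_n)\}$, where $o_n$ is fixed by $f$ and $p_n$ is not. The spaces $X_n$ do not depend on these points. By a diagonal argument we can therefore arrange that, for every $m$, the images of the $p_n$ with $n\geq m$ are dense in $X_m$.

Every $k_n$ is even and $r_{n+1}=r_n+k_n$. It follows that
$$r_n\text{ is odd},\qquad \dim X_n=2r_n+2-s,\qquad k_n>3+k_0+\dots+k_{n-1}. \tag{2.1}$$

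**Definition 2.1.** Let $A_n$ be the algebra of continuous sections of $\operatorname{End}E_n$. We define $A$ as the inductive limit along the unital embeddings
$$\varphi_n\colon A_n\to A_{n+1},\qquad \varphi_n(a)=a\oplus\bigoplus_{p\in S_n}a(p)\otimes1\otimes1 .$$

**Lemma 2.2.** *The AH algebra $A$ is simple and has a unique tracial state $\tau$.*

*Proof.* A nonzero $a\in A_m$ is nonzero at the image of some $p_n$. Its image in $A_{n+1}$ then vanishes nowhere and so is full. This proves simplicity.

Tracial states on $A_n$ are probability measures on $X_n$. Restriction along $\varphi_n$ sends a measure to $r_n/r_{n+1}$ times its pushforward, plus a fixed measure on $S_n$. Since $r_n/r_{n+1}<1/2$, the inverse limit of the trace spaces is a single point. ∎

### 2.2 The action of $\mathrm{Pin}_2^-$

Each $W_n$ has an antiunitary lift of $f$ with square $(-1)^{e_n}$. Here $e_n=0$ in cases (a) and (b), and $e_n=1$ in case (c), where the lift is the quaternionic structure. The bundles $E_0$ and $L_n$ have the standard lifts of square one.

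**Proposition 2.3.** *The group $\mathrm{Pin}_2^-$ acts continuously on $A$, with $T$ antilinear and with $U(1)$ acting by asymptotically inner automorphisms.*

*Proof.* The set $S_n$ is invariant under $f$. Direct sums and tensor products of the above lifts therefore define inductively an antiunitary lift $\mathsf t_n$ of $f$ to $E_n$. For $z\in U(1)$ define unitaries $\gamma_n(z)\in A_n$ by
$$\gamma_0(z)=1,\qquad\gamma_{n+1}(z)=\varphi_n(\gamma_n(z))\cdot(1\oplus z^{e_n}).$$
By induction, $\mathsf t_n\gamma_n(z)=\gamma_n(\bar z)\mathsf t_n$ and $\mathsf t_n^2=\gamma_n(-1)$. So conjugation defines an action of $\mathrm{Pin}_2^-$ on $A_n$.

The map $\varphi_n$ intertwines conjugation by $\mathsf t_n$ and by $\mathsf t_{n+1}$. It also intertwines the circle actions, because the unitaries $1\oplus z'$ with $z'\in U(1)$ commute with $\varphi_n(A_n)$. We obtain an action on $A$. Varying $z'$ joins the $\gamma_n(z)$ to a continuous path of unitaries in $A$. This path eventually implements the action of $z$ on each $A_m$. ∎

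### 2.3 K-theory and cohomology

Let $Y$ be a connected finite complex. A *family* over $Y$ is an element $\zeta$ of
$$K_0(C(Y)\otimes A)=\varinjlim K^0(X_n\times Y).$$
Its *fibre* is its restriction to a point of $Y$, an element of $K_0(A)$. Representatives at successive stages are related by
$$\zeta_{n+1}=\zeta_n+\sum_{p\in S_n}\zeta_n|_{p\times Y}\otimes W_n\otimes L_n . \tag{2.2}$$
In particular $K_*(A)$ is the increasing union of the free abelian groups $K^*(X_n)$, and $\tau(\xi)=\operatorname{rk}\xi_n/r_n$. For a class $\xi\in K_0(A)$ of trace one we have
$$\xi_{n+1}=\xi_n+V_n\otimes L_n,\qquad V_n:=W_n^{\oplus3r_n}.$$

Let $R_n=H^*(X_n;\mathbb C)$ and $R=\bigcup_nR_n$. We denote the ideals of positive degree by $I_n$ and $I$, and the part of $I$ with the parity of $a$ by $I^{[a]}$. Let $N$ be the derivation of $R$ which multiplies a homogeneous element by its degree.

For $a\geq1$ let $K_a^\circ=\bigcup_n\widetilde K^0(X_n\wedge S^a)\subset K_a(A)$. On these classes the connecting maps are pullbacks. For odd $a$ this is all of $K_a(A)$, and for even $a$ it is $\beta^{a/2}\ker\tau$. Let $\omega_a\in H^a(S^a)$ be the generator. The formula
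$$c(x)=1+\lambda_a(x)\times\omega_a$$
defines an additive map $\lambda_a$ from $K_a^\circ$ to integral cohomology. On a suspension we have $c_m=(-1)^{m-1}(m-1)!\operatorname{ch}_m$. Hence $\lambda_a$ induces an isomorphism $K_a^\circ\otimes\mathbb C\cong I^{[a]}$, and
$$\lambda_{a+2}(\beta x)=-\tfrac12(N+a)\lambda_a(x). \tag{2.3}$$

**Example 2.4.** For a line bundle $L$ with first Chern class $h$ we have $\lambda_2(\beta(L-1))=-h/(1+h)$. The map $\lambda_1$ sends a generator of $K^{-1}(S^3)$ to a generator of $H^3(S^3;\mathbb Z)$.

## 3 A characteristic number for families

We define the number $Z$ using the inductive system, and then show that up to sign it only depends on the algebra.

### 3.1 Definition and product formula

For a vector bundle $V$ of rank $k_n$ on any base we have $c(V\otimes L_n)=\sum_ic_i(V)(1+h_n)^{k_n-i}$. So for $0\leq j\leq k_n$,
$$\int_{\mathbb{CP}^{k_n}}c(V\otimes L_n)\,h_n^j=\sum_{i\leq j}\binom{k_n-i}{j-i}c_i(V). \tag{3.1}$$
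For $j=0$ this is equal to $1$.

**Definition 3.1.** Let $\xi\in K_0(A)$ have trace one. Let $\zeta$ be a family with fibre $\xi$ over a closed connected oriented $s$-manifold $Y$, and let $z\in R$. For large $n$ we set
$$Z(Y,\zeta)=\int_{X_n\times Y}c(\zeta_n)=\int_{X_n\times Y}c_{r_n+1}(\zeta_n),\qquad \phi_\xi(z)=\int_{X_n}c(\xi_n)\,z .$$

Neither expression depends on $n$. Indeed, $\zeta_n|_{p\times Y}$ has rank $r_n>s/2$, so it is the class of a vector bundle. The sum in (2.2) therefore has the form $V\otimes L_n$ for a bundle $V$ of rank $k_n$ on $X_n\times Y$, and (3.1) applies with $j=0$.

**Example 3.2.** Let $Y=S^{a_1}\times\dots\times S^{a_k}$ and $x_i\in K_{a_i}(A)$. We call $\zeta=\xi+\sum_i\operatorname{pr}_i^*x_i$ a *product family*. If $\sum a_i=s$ and $x_i\in K_{a_i}^\circ$, the Whitney formula gives
$$Z(Y,\zeta)=\pm\,\phi_\xi\big(\lambda_{a_1}(x_1)\cdots\lambda_{a_k}(x_k)\big), \tag{3.2}$$
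where the sign only depends on $a_1,\dots,a_k$.

The functional $\phi_\xi$ vanishes on odd classes. It is nondegenerate in the following sense.

**Lemma 3.3.** *Suppose that $\xi$ is represented on $X_n$, and that $w\in R_n$ satisfies $\phi_\xi(wI_n)=0$. Then $w$ vanishes in all degrees below $\dim X_n$. In particular, $\phi_\xi(wI)=0$ implies $w=0$.*

*Proof.* Otherwise apply Poincaré duality to the lowest degree component of $w$. It gives a homogeneous $z\in I_n$ such that $wz$ is the orientation class of $X_n$, and then $\phi_\xi(wz)=1$. For the last claim, increase $n$. ∎

### 3.2 An intrinsic description

For a C\*-algebra $D$ with unitisation $D^+$, let $\mathcal K(D)$ be the union over $k$ of the spaces of projections in $M_{2k}(D^+)$ which are congruent to $1_k\oplus0$ modulo $M_{2k}(D)$. Let $\mathcal B(D)$ be the subspace of projections $1_k\oplus p$ with $p\in M_k(D)$.

We use standard properties of these spaces, see [Bla98]. For a finite complex $Y$ we have $[Y,\mathcal K(D)]=K_0(C(Y)\otimes D)$. The homotopy groups of both spaces, and hence their homology groups, commute with inductive limits. Linear and antilinear automorphisms of $D$ act entrywise on the pair.

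From now on $D=A\otimes\mathbb K$. For $\xi\in K_0(A)$ of trace one, let $\mathcal K_\xi$ be the corresponding path component of $\mathcal K(D)$, and let $\mathcal B_\xi=\mathcal K_\xi\cap\mathcal B(D)$. Since $A_n\otimes\mathbb K\cong C(X_n,\mathbb K)$, the corresponding inclusion $\mathcal B_n\subset\mathcal K_n$ at stage $n$ is weakly equivalent to
$$\operatorname{Map}(X_n,BU(r_n))\longrightarrow\operatorname{Map}(X_n,BU),$$
restricted to the component of $\xi_n$.

The group $H^*(BU,BU(r))$ is the ideal of $H^*(BU)$ generated by the $c_j$ with $j>r$. So the evaluation map gives a relative class
$$Z_n=\int_{X_n}\operatorname{ev}^*c_{r_n+1}\in H^s(\mathcal K_n,\mathcal B_n;\mathbb Z).$$
Its value on $\zeta_*[Y]$ is $Z(Y,\zeta)$.

**Lemma 3.4.** *The space $H_*(\mathcal K_n,\mathcal B_n;\mathbb Q)$ is spanned by the classes $\zeta_*[Y]$ of product families at stage $n$.*

*Proof.* Translation by $\xi_n$ identifies $\mathcal K_n$ with a connected infinite loop space. Its rational Pontryagin ring is generated by spherical classes [MM65, Appendix]. Hence product families span $H_*(\mathcal K_n;\mathbb Q)$.

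The space $\mathcal B_n$ is connected, because $2r_n>\dim X_n$. By a theorem of Thom ([Tho57], see also [AB83, §2]), its rational cohomology is generated by the Künneth components of the classes $\operatorname{ev}^*c_j$. These extend to $\mathcal K_n$. So $H_*(\mathcal B_n;\mathbb Q)\to H_*(\mathcal K_n;\mathbb Q)$ is injective, and the absolute homology maps onto the relative homology. ∎

**Proposition 3.5.** *Write $H_j=H_j(\mathcal K_\xi,\mathcal B_\xi;\mathbb Z)$. Then $H_j=0$ for $j<s$, and the classes $Z_n$ define an isomorphism $Z\colon H_s\to\mathbb Z$. Moreover $H_{s+1}\cong K_1(A)\otimes H_s$, naturally with respect to linear and antilinear automorphisms of $D$.*

*Proof.* Put $r=r_n$. The homotopy fibre $\mathcal F_n$ of $\mathcal B_n\to\mathcal K_n$ is the space of sections of a bundle over $X_n$ with fibre $U/U(r)$. The lowest cells of $U/U(r)$ form $\Sigma(\mathbb{CP}^{r+1}/\mathbb{CP}^{r-1})$, whose attaching map is $r$ times the Hopf map [Jam76]. Since $r$ is odd, $U/U(r)$ is $2r$-connected with $\pi_{2r+1}=\mathbb Z$ and $\pi_{2r+2}=0$.

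The product cell structure on $X_n$ has one top cell, of dimension $2r+2-s$. All other cells have dimension at most $2r-s$, so the space of sections over their union is $s$-connected. Restriction to this union is a fibration with fibre $\Omega^{2r+2-s}(U/U(r))$. It follows that $\mathcal F_n$ is $(s-2)$-connected, with
$$\pi_{s-1}\mathcal F_n=\mathbb Z,\qquad\pi_s\mathcal F_n=0 .$$

The generator of $\pi_{s-1}\mathcal F_n=\pi_s(\mathcal K_n,\mathcal B_n)$ is supported on the top cell. The class $c_{r+1}$ takes the value $\pm1$ on the generator of $\pi_{2r+2}(BU,BU(r))$, so $Z_n$ takes the value $\pm1$ on our generator. By the Hurewicz theorem, $Z_n\colon H_s(\mathcal K_n,\mathcal B_n)\to\mathbb Z$ is an isomorphism, and the local system $\pi_{s-1}\mathcal F_n$ is trivial.

By Lemma 3.4 and Definition 3.1, these isomorphisms commute with the connecting maps. So the homotopy fibre $\mathcal F$ of $\mathcal B_\xi\to\mathcal K_\xi$ has the same properties. The Hurewicz map $\pi_s\mathcal F\to H_s\mathcal F$ is onto, whence $H_s\mathcal F=0$. The relative Serre spectral sequence now gives all the claims, using $H_1(\mathcal K_\xi)=K_1(A)$. ∎

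## 4 Involutions and their action on K-theory

In this section and the next, $\alpha$ denotes a hypothetical antilinear \*-automorphism of $D$ with $\alpha^2=\mathrm{id}$. We show that on K-theory it looks like $T$.

### 4.1 From antilinear to linear symmetries

The densely defined lower semicontinuous trace on $D$ is unique up to scale, and $\alpha$ is an involution. Hence $\tau\circ\alpha_*=\tau$. So $\alpha$ maps $(\mathcal K_\xi,\mathcal B_\xi)$ homeomorphically to the pair of another class of trace one. By Proposition 3.5 there is a sign $\epsilon(\xi)$ such that
$$Z(Y,\alpha_*\zeta)=\epsilon(\xi)\,Z(Y,\zeta) \tag{4.1}$$
for all families $\zeta$ with fibre $\xi$.

The antilinearity of $\alpha$ shows up in the sign in $\alpha_*\beta=-\beta\alpha_*$. We remove this sign by defining complex linear bijections
$$\Theta_a=\mathrm i^{-a}\,\lambda_a\,\alpha_*\,\lambda_a^{-1}\colon I^{[a]}\to I^{[a]} .$$
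In exchange, $\Theta_a^2=(-1)^a$ is the parity operator. This is the passage to the opposite fermionic group described in Section 1.2.

Write $\phi=\phi_{[1]}$ and $\phi'=\phi_{\alpha_*[1]}$. Equations (2.3), (3.2) and (4.1) give
$$\Theta_{a+2}(N+a)=(N+a)\Theta_a, \tag{4.2}$$
$$\phi'(\Theta_{a_1}x_1\cdots\Theta_{a_k}x_k)=\kappa\,\phi(x_1\cdots x_k)\qquad\text{for }\textstyle\sum a_i=s,\ x_i\in I^{[a_i]}, \tag{4.3}$$
where $\kappa=\mathrm i^{-s}\epsilon([1])=\pm1$.

**Lemma 4.1.** *There are a graded algebra automorphism $g$ of $R$ and a class $\ell\in R$ of degree two such that*
$$\Theta_ax=(1+\ell)^{-(j+a)/2}g(x)$$
*for all $a\geq 1$ and all $x\in I^{[a]}$ of degree $j$.*

*Proof.* Let $a+b<s$. Compare (4.3) for $(a,b,s-a-b)$ and for $(a+b,s-a-b)$. By Lemma 3.3 we obtain
$$\Theta_{a+b}(xx')=\Theta_a(x)\,\Theta_b(x'). \tag{4.4}$$
In particular $\Theta_{a+2}(x)\Theta_2(x')=\Theta_a(x)\Theta_4(x')$ for $a\leq4$ and $x'$ even. Take $x'=\Theta_2^{-1}h_n$. Write $\Theta_4x'$ as a polynomial in $h_n$, with coefficients in the algebra generated by the other generators of $R$, and let $\mu_n$ be the coefficient of $h_n^1$. Comparing coefficients gives
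$$\Theta_{a+2}x=\mu_n\Theta_ax\qquad\text{for $a\le 4$, each fixed $x$, and all large $n$.} \tag{4.5}$$

Now let $x\neq0$ have degree $j>0$, let $a\in\{1,2\}$ have the parity of $j$, and put $y=\Theta_ax$. For large $n$, (4.2) and (4.5) give
$$(N+a)y=(j+a)\mu_ny,\qquad(N+a+2)(\mu_ny)=(j+a+2)\mu_n^2y . \tag{4.6}$$
Let $j'$ be the lowest degree occurring in $y$, and let $\mu$ be the constant term of $\mu_n$. In degree $j'$ the first equation reads $j'+a=(j+a)\mu$, so $\mu\neq0$. The second then reads $j'+a+2=(j+a+2)\mu$. Hence $\mu=1$ and $j'=j$. In particular $\mu_n$ is invertible.

Subtracting $\mu_n$ times the first equation in (4.6) from the second gives $(N\mu_n)y=2(\mu_n^2-\mu_n)y$. Equivalently,
$$\big((N-2)(\mu_n^{-1}-1)\big)\,y=0 .$$
The elements $y$ under consideration span $I$. So this equation holds for each fixed $y\in I$ and all large $n$. Applying it to homogeneous $y$, we see that every homogeneous component of $\mu_n^{-1}-1$ of degree other than two annihilates $y$. If $\ell_n$ is the component of degree two, then
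$$\mu_n^{-1}y=(1+\ell_n)y\qquad\text{for each fixed $y\in I$ and all large $n$.}$$
By (4.5), $(1+\ell_n)h_0=\Theta_2\Theta_4^{-1}h_0$ for large $n$. Multiplication by $h_0$ is injective in degree two, so $\ell_n$ is eventually equal to a fixed class $\ell$.

The first equation of (4.6) now says $(N+a)y=(j+a)(1+\ell)^{-1}y$. Substituting $y=(1+\ell)^{-(j+a)/2}y_0$ turns it into $Ny_0=jy_0$. We define $g(x)=y_0$ and $g(1)=1$. This gives the claimed formula for $a\leq2$, and (4.2) extends it to all $a$. The map $g$ is multiplicative by (4.4). It is bijective because $\Theta_a$ is bijective and $g(x)$ is the lowest degree term of $\Theta_ax$. ∎

### 4.2 Rigidity

Let $f_+=f$, and let $f_-$ be the composite of $f$ with inversion on each of the four factors $S^3=SU(2)$. Inversion has degree $-1$, so $f_-^*=(-1)^Nf^*$ on $R$.

**Proposition 4.2.** *There is $f'\in\{f_+,f_-\}$ such that $\alpha_*x=\overline{f'^*x}$ for all $n$, all $a\geq0$ and all $x\in K^{-a}(X_n)\subset K_a(A)$.*

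*Proof.* Put $g_\pm=\mathrm i^Nf_\pm^*$. Conjugation multiplies $c_m$ by $(-1)^m$, so
$$\mathrm i^{-a}\lambda_a\big(\overline{f_\pm^*x}\big)=g_\pm\lambda_a(x).$$
We will show that $\ell=0$, that $g=g_\pm$, and that $\alpha_*[1]=[1]$.

*The generators.* Define the height of a class of degree two as its largest non-vanishing power. For $u\in H^2(X_0;\mathbb C)$, the height of $u+\sum b_nh_n$ is the height of $u$, which is at most three, plus the sum of those $k_n$ with $b_n\neq0$. By (2.1), the classes of height $k_n$ are the nonzero multiples of $h_n$, and those of height at most three form $H^2(X_0;\mathbb C)$. The degree three part of $R$ is $H^3(X_0;\mathbb C)$. Hence $g(h_n)=b_nh_n$ for scalars $b_n$, and $g$ preserves every $R_n$.

*The twisting bundles.* Choose $n$ so large that $\ell\in R_n$ and that $\alpha_*[1]$ is represented on $X_n$. Let $\chi_{n,j}\in R_n$ be the right side of (3.1) for $V=V_n$. Both $\phi$ and $\phi'$ vanish on $z(h_n^j-\chi_{n,j})$ for all $z\in R_n$.

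On the even part of $R$, define an algebra automorphism by $\psi(x)=(1+\ell)^{-\deg(x)/2}g(x)$. It preserves the even parts of $R_n$ and $I_n$. Equation (4.3) with $k=1$ says that $\phi'((1+\ell)^{-s/2}\psi(x))=\kappa\phi(x)$ for even $x\in I$. Taking $x=z(h_n^j-\chi_{n,j})$ gives
$$\phi'\Big((1+\ell)^{-s/2}\,\psi(z)\,\big(b_n^j(1+\ell)^{-j}\chi_{n,j}-\psi(\chi_{n,j})\big)\Big)=0$$
for all even $z\in I_n$. By Lemma 3.3,
$$b_n^j(1+\ell)^{-j}\chi_{n,j}=\psi(\chi_{n,j})\qquad\text{in degrees below }\dim X_n .$$

For $j=1$, the constant term gives $b_n=1$. If $W_n$ is trivial, then $\chi_{n,1}=k_n$, and degree two gives $\ell=0$. Thus $\psi=g$. Degree $2j$ now shows that $g$ fixes $c_j(V_n)$ whenever $n$ is large and $2j<\dim X_n$. So it fixes $\operatorname{ch}(W_n)$ in these degrees.

The entries (b) show that $g$ fixes $h_0+\dots+h_{n-1}$ for arbitrarily large $n$. Hence $g(h_i)=h_i$ for every $i$. The entries (a) have Chern character $(1+g_+)\operatorname{ch}F_j$. So $g$ fixes every even class of $R_0$ that is fixed by $g_+$.

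*The base.* Let $H_\pm\subset H^3(X_0;\mathbb C)$ be the $\pm1$ eigenspaces of $f^*$. Both are two dimensional, and $g_+$ acts on them by $\mp\mathrm i$. Also $g_+(u_i)=-u_i$. Therefore $g$ fixes
$$v_+v_-,\qquad u_iv_+v_+',\qquad u_1u_2\qquad\text{for all } v_+,v_+'\in H_+,\ v_-\in H_- .$$
The first kind of class shows that $g$ preserves every plane spanned by nonzero vectors $v_+$ and $v_-$. Intersecting such planes, we see that $g$ preserves each line in $H_\pm$. So it acts on $H_\pm$ by scalars $\nu^{\pm1}$. The second kind gives $g(u_i)=\nu^{-2}u_i$, and the third gives $\nu^4=1$.

On $H^3$ the map $\mathrm ig=\lambda_1\alpha_*\lambda_1^{-1}$ is defined over $\mathbb Q$, and so is $H_+$. Hence $\mathrm i\nu$ is rational, and $\nu=\mp\mathrm i$. This proves $g=g_\pm$, and with it the proposition on $K_a^\circ$ for all $a\geq1$.

*The unit.* We have $E_n\cong\overline{f^*E_n}$, and $g=g_+$ on even classes. So $g$ fixes $c(E_n)$, and it acts on the orientation class of $X_n$ by a sign. Hence $\phi\circ g=\pm\phi$ on $R_n$, and (4.3) gives $\phi'=\pm\phi$ on $I_n$ for large $n$. The sign is positive, as one sees on the orientation class. By Poincaré duality, $\alpha_*[1]$ and $[1]$ have the same Chern classes on $X_n$ below the top degree. Apply this on $X_{n+1}$ and cancel $c(V_n\otimes L_n)$ to get equality in all degrees on $X_n$. So $\alpha_*[1]=[1]$.

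Rationally, $K^0(X_n)$ is spanned by $[E_n]$ and the classes of rank zero. Both maps in the statement fix $[E_n]$ and anticommute with $\beta$, and all groups are torsion free. The proposition follows. ∎

**Corollary 4.3.** *There is a subgroup $M\subset K_1(A)$ with $K_1(A)=M\oplus\alpha_*M$.*

*Proof.* By the Künneth theorem, $K^{-1}(X_n)$ is the direct sum of two subgroups. One is odd on the first copy of $Q$ and even on the second, and the other is even on the first and odd on the second. This decomposition is compatible with the connecting maps, and $\alpha_*$ exchanges the summands. ∎

## 5 Reflections and the obstruction to real forms

So far everything we know about $\alpha$ is also true for $T$. We now use that $\alpha$ defines an honest action of $\mathbb Z_2$ on $(\mathcal K(D),\mathcal B(D))$.

### 5.1 A selection rule

**Definition 5.1.** Let $Y$ be a closed connected manifold with a smooth involution $\iota$.

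1. We say that $Y$ has *type $q$* if $TY\oplus U\cong Y\times U'$ equivariantly, for real representations $U,U'$ of $\mathbb Z_2$ such that $U'$ contains $q$ more copies of the sign representation than $U$.
2. A family over $Y$ is *Real* if it is the complexification of a $K_0$-class of the real C\*-algebra $\{a\in C(Y,D): a\circ\iota=\alpha\circ a\}$.

An involution of type $q$ has degree $(-1)^q$. Real families are represented by equivariant maps $Y\to\mathcal K(D)$. They form a group, are preserved by equivariant pullback, and include all families of the form $\zeta+\iota^*\alpha_*\zeta$ (see Appendix A). A class in $K_0(A)$ is called Real if it is a Real family over a point.

**Example 5.2.** Let $S^2_0$ be the 2-sphere with the trivial involution, and let $S^2_1$ be the 2-sphere with rotation by $\pi$. Then $S^2_\delta$ has type $2\delta$. If $Y'$ is a product of spheres, then $Y'\times Y'$ with the exchange involution has type $\dim Y'$. Types add under products.

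Fix a class $\xi$ of trace one with $\alpha_*\xi=\xi$. We write $H_j=H_j(\mathcal K_\xi,\mathcal B_\xi;\mathbb Z)$ and $\epsilon=\epsilon(\xi)$, and regard $Z$ as a class in $H^s(\mathcal K_\xi,\mathcal B_\xi;\mathbb Z)$.

**Lemma 5.3.** *If $z\in H_{s+2}$ satisfies $\alpha_*z=\epsilon z$, then $\langle Sq^2Z,z\rangle=0$.*

*Proof.* For large $n$, let $\alpha_n$ be the self-map of $(\mathcal K_n,\mathcal B_n)$ given by precomposition with $f'$ and conjugation on $BU$. By Proposition 4.2 it acts on product families as $\alpha$ does. By Lemma 3.4, the maps induced by the $\alpha_n$ on rational homology therefore commute with the connecting maps, and their limit is $\alpha_*$. In particular $\alpha_n^*Z_n=\epsilon Z_n$. Moreover, for large $n$ the class $z$ comes from an integral class $z_n$ at stage $n$ with $\alpha_{n*}z_n=\epsilon z_n$ rationally.

Put $r=r_n$ and $v=h_0+\dots+h_{n-1}$. Since all $k_i$ are even, $v$ reduces to $w_2(X_n)$. Also $f'^*v=-v$. Define
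$$Z_n'=\int_{X_n}\Big(\operatorname{ev}^*(c_1c_{r+1}+r\,c_{r+2})+v\cdot\operatorname{ev}^*c_{r+1}\Big)\in H^{s+2}(\mathcal K_n,\mathcal B_n;\mathbb Z).$$
Modulo two we have $Sq^2c_{r+1}=c_1c_{r+1}+rc_{r+2}$. The Cartan and Wu formulas on the oriented manifold $X_n$ give $Sq^2\int_{X_n}b=\int_{X_n}(Sq^2b+w_2b)$ for every class $b$. Hence $Z_n'$ reduces to $Sq^2Z_n$.

Conjugation multiplies $c_j$ by $(-1)^j$, and $f'$ negates $v$. Thus each term of $Z_n'$ transforms under $\alpha_n$ with the sign opposite to that of $Z_n$, which means $\alpha_n^*Z_n'=-\epsilon Z_n'$. The integer $\langle Z_n',z_n\rangle$ is therefore its own negative, and so it vanishes. ∎

**Proposition 5.4.** *For $i=1,2$, let $\zeta_i$ be a Real family with fibre $\xi$ over a closed connected oriented $s$-manifold $Y_i$ of type $q_i$. If both numbers $Z(Y_i,\zeta_i)$ are odd, then $q_1\equiv q_2\pmod 4$.*

*Proof.* Represent $\zeta_i$ by an equivariant map $Y_i\to\mathcal K_\xi$. Since $Z(Y_i,\zeta_i)\neq0$, equation (4.1) gives $(-1)^{q_i}=\epsilon$. It remains to show that $\binom{q_1}2\equiv\binom{q_2}2\pmod2$.

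Consider the Borel construction $\mathcal P=(\mathcal K_\xi,\mathcal B_\xi)\times_{\mathbb Z_2}S^\infty$. Let $\pi$ be the projection from its double cover, and let $t$ be the first Stiefel–Whitney class of this cover. Since $H_j=0$ for $j<s$, there is a unique $\widetilde Z\in H^s(\mathcal P;\mathbb F_2)$ with $\pi^*\widetilde Z=Z$ modulo two.

The closed manifold $M_i=Y_i\times_{\mathbb Z_2}S^2$, formed with the antipodal action on $S^2$, maps to $\mathcal P$. It fibres over $\mathbb{RP}^2$, its total Stiefel–Whitney class is $(1+t)^{q_i+3}$, and $t^2$ is dual to the fibre $Y_i$. Its second Wu class is $w_2+w_1^2=\binom{q_i}2t^2$. Let $\mathbb Z_{-\epsilon}$ be the local system on which $\mathbb Z_2$ acts by $-\epsilon=(-1)^{q_i+3}$. The fundamental class of $M_i$ defines an element $m_i\in H_{s+2}(\mathcal P;\mathbb Z_{-\epsilon})$, and
$$\langle t^2\widetilde Z,m_i\rangle=1,\qquad\langle Sq^2\widetilde Z,m_i\rangle=\binom{q_i}2\pmod 2. \tag{5.1}$$

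We claim that $m_1-m_2$ lies in the image of $\pi_*\colon H_{s+2}\to H_{s+2}(\mathcal P;\mathbb Z_{-\epsilon})$. In the spectral sequence of the double cover, the cokernel of $\pi_*$ is built from subquotients of
$$H_1(\mathbb Z_2;H_{s+1}\otimes\mathbb Z_{-\epsilon})\qquad\text{and}\qquad H_2(\mathbb Z_2;H_s\otimes\mathbb Z_{-\epsilon}).$$
The first group vanishes, since its coefficients form an induced module by Proposition 3.5 and Corollary 4.3. The second has order two. So the cokernel has at most two elements. The class $t^2\widetilde Z$ vanishes on the image of $\pi_*$, so by (5.1) both $m_i$ are nonzero in the cokernel. This proves the claim.

Write $m_1-m_2=\pi_*z$. The transfer of $m_i$ to the double cover is the image of $[Y_i\times S^2]$. This is zero, because the map to $\mathcal K_\xi$ factors through the $s$-manifold $Y_i$. The transfer of $\pi_*z$ is $z-\epsilon\alpha_*z$. Hence $\alpha_*z=\epsilon z$, and Lemma 5.3 gives
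$$\binom{q_1}2-\binom{q_2}2=\langle Sq^2\widetilde Z,\pi_*z\rangle=\langle Sq^2Z,z\rangle=0\pmod2 .\qquad∎$$

### 5.2 The main theorem

**Theorem 5.5.** *The algebra $A$ is a simple, separable, unital AH algebra with a unique tracial state. It carries a continuous action of $\mathrm{Pin}_2^-$ in which $T$ is antilinear and $U(1)$ acts by asymptotically inner automorphisms. No C\*-algebra Morita equivalent to $A$ has a real form.*

*Proof.* By Lemma 2.2 and Proposition 2.3, only the last claim remains. Suppose that an algebra Morita equivalent to $A$ has a real form. A nonzero positive element of the real form generates an invariant hereditary subalgebra. It is $\sigma$-unital, and it is full by simplicity. Its stabilisation is isomorphic to $D$ by [BGR77]. So $D$ has a real form $B$, given by an involution $\alpha$ as above.

**Step 1: a Real class of trace one.** By Proposition 4.2, Corollary 4.3 and Corollary A.2, the class $[1]$ is the sum of a class which is Real for $B$ and a class which is Real for $B\otimes_{\mathbb R}\mathbb H$. Represent both on some $X_m$. Since $r_m$ is odd, one of them has odd rank. The algebra $B\otimes_{\mathbb R}\mathbb H$ is a real form of $M_2(D)\cong D$, so we may use it in place of $B$. Hence we can assume that there is a Real class of odd rank on $X_m$.

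By Proposition 4.2, $\alpha_*$ fixes the class of the trivial line bundle on $X_m$ and all the classes $L_i-1$. Even multiples of these classes are therefore Real. Adding an even multiple of the trivial line bundle, we get a Real class $\xi^0$ of rank $r_m$ on $X_m$. Consider the Real classes of trace one
$$\xi=\xi^0+2\sum_{i<m}a_i(L_i-1),\qquad a_i\geq0 .$$
Modulo two, $c(\xi_m)=c(\xi^0_m)\prod(1+h_i^2)^{a_i}$. Every $k_i$ is even, so $\prod_{i<m}h_i^{k_i}$ is an $\mathbb F_2$-linear combination of the products $\prod(1+h_i^2)^{a_i}$.

Let $\omega_Q$ be the orientation class of $Q\times Q$. The integral of $c(\xi^0_m)\,\omega_Qu_1u_2u_3\prod h_i^{k_i}$ over $X_m$ is $\pm1$. We can thus choose the $a_i$ in such a way that the functional $\Phi(z)=\phi_\xi(\omega_Qz)\bmod2$, defined on integral classes, satisfies
$$\Phi(u_1u_2u_3)=1 . \tag{5.2}$$

**Step 2: three elements of $\mathbb F_2$.** Let $\mathcal O_i$ be the line bundle with first Chern class $u_i$, and put $x_i=\beta(\mathcal O_i-1)\in K_2(A)$. Proposition 4.2 gives $\alpha_*(\mathcal O_i-1)=-(\mathcal O_i-1)$, so $\alpha_*x_i=x_i$. By Corollary A.2 we can write
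$$x_i=x_i^0+x_i^1,$$
where $x_i^\delta\in K_2(A)$ is fixed by $\alpha_*$ and is Real over $S^2_\delta$. The class $\beta^{-1}x_i^\delta$ is negated by $\alpha_*$ and so has trace zero. Hence $x_i^\delta\in K_2^\circ$.

Put $y_i^\delta=\lambda_2(x_i^\delta)$, so that $y_i^0+y_i^1\equiv u_i$ modulo two. Define
$$d_1=\Phi(y_1^1u_2u_3),\qquad d_2=\Phi(u_1y_2^1u_3),\qquad d_3=\Phi(u_1u_2y_3^1).$$
We will show that $d_i+d_j=1$ for all $i<j$. Adding these three equations gives $0=1$, which proves the theorem. By symmetry it is enough to treat $d_1+d_2$.

**Step 3: two kinds of test families.** Choose $n$ with $W_n=W_{12}$, so large that $\xi$ and all $x_i^\delta$ are represented at stage $n$. Write $k=k_n$, $h=h_n$ and $L=L_n$. Since $r_n$ is odd, we have $k=6r_n\equiv2\pmod4$ and
$$c(V_n\otimes L)\equiv(1+h)^k+u_1u_2(1+h)^{k-2}\pmod 2.$$
Thus, modulo two,
$$\begin{aligned}
\int_{\mathbb{CP}^k}c(V_n\otimes L)\,h^2&=\binom k2+u_1u_2=1+u_1u_2,\\
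\int_{\mathbb{CP}^k}c(V_n\otimes L)\,\frac{h^4}{(1+h)^2}&=\binom{k-2}2+u_1u_2=u_1u_2 .
\end{aligned} \tag{5.3}$$

All test families will have the Real fibre $\xi^+=\xi+2(L-1)$. For this class, $\phi_{\xi^+}(z)=\phi_\xi((1+h)^2z)$.

For $j=1,2$, let $Y_j'=S^1\times S^1\times(S^2)^j$. Let $\vartheta_j$ be the product family over $Y_j'$ with fibre zero which has the generators of $K^{-1}(S^3)$ of the first copy of $Q$ on the two circles, and $\beta(L-1)$ on each 2-sphere. The family
$$\widehat\vartheta_j=\operatorname{pr}_1^*\vartheta_j+\operatorname{pr}_2^*\alpha_*\vartheta_j$$
is Real over $Y_j'\times Y_j'$ with the exchange involution, and it is again a product family. By Example 2.4 and Proposition 4.2, its contribution to the product in (3.2) is $\omega_Q\,h^{2j}/(1+h)^{2j}$ modulo two.

For $\delta\in\{0,1\}^3$ consider the Real family
$$\xi^++x_1^{\delta_1}+x_2^{\delta_2}+x_3^{\delta_3}+\widehat\vartheta_1\qquad\text{over}\qquad S^2_{\delta_1}\times S^2_{\delta_2}\times S^2_{\delta_3}\times Y_1'\times Y_1' .$$
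This manifold has dimension $14$ and type $2(\delta_1+\delta_2+\delta_3)+4$. By (3.2) and (5.3), the parity of $Z$ is
$$a(\delta)=\Phi\big(y_1^{\delta_1}y_2^{\delta_2}y_3^{\delta_3}(1+u_1u_2)\big).$$

For $\delta_3\in\{0,1\}$ consider also the Real family
$$\xi^++x_3^{\delta_3}+\widehat\vartheta_2\qquad\text{over}\qquad S^2_{\delta_3}\times Y_2'\times Y_2' .$$
This manifold has dimension $14$ and type $2\delta_3+6$. The parity of $Z$ is
$$b(\delta_3)=\Phi\big(u_1u_2\,y_3^{\delta_3}\big).$$

**Step 4: the selection rule.** By Proposition 5.4 there is $\rho\in\mathbb F_2$ such that each of these ten families with odd $Z$ has type $2\rho$ modulo four. In other words,
$$(\delta_1+\delta_2+\delta_3)\,a(\delta)=\rho\,a(\delta),\qquad(\delta_3+1)\,b(\delta_3)=\rho\,b(\delta_3).$$
Sum the first equation over $\delta$ and the second over $\delta_3$. We use $y_i^0+y_i^1=u_i$ and (5.2). The factor $1+u_1u_2$ drops out, because every resulting product contains $u_1$ or $u_2$, and $u_i^2=0$. We obtain
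$$d_1+d_2+d_3=\rho,\qquad d_3+1=\rho .$$
Hence $d_1+d_2=1$, as required. ∎

**Remark 5.6.** One cannot replace "asymptotically inner" by "inner". Let $A'$ be simple and unital, and let $\theta$ be an antilinear automorphism with $\theta^2=\operatorname{Ad}u$. Since $\theta$ commutes with $\theta^2$, we have $\theta(u)=zu$ for a scalar $z$. After multiplying $u$ by a square root of $z$ we may assume $\theta(u)=u$. The unitary $w=\left(\begin{smallmatrix}0&u^*\\1&0\end{smallmatrix}\right)$ satisfies $w\,\theta(w)=u^*\oplus u^*$. So $\operatorname{Ad}w\circ\theta$ is an antilinear involution of $M_2(A')$.

## A Real K-theory

This appendix states the facts about real K-theory used above. References are [Ati66, Sch93, Boe02].

Let $B$ be a real C\*-algebra with complexification $D$ and conjugation $\alpha$. Write $KO_j$ for the K-groups of $B$ and $K_j$ for those of $D$. There are complexification and realification maps $\mathbf c\colon KO_j\to K_j$ and $\mathbf r\colon K_j\to KO_j$. With $\eta$ denoting multiplication by the Hopf class, there is a long exact sequence
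$$\cdots\to KO_{j-1}\xrightarrow{\ \eta\ }KO_j\xrightarrow{\ \mathbf c\ }K_j\xrightarrow{\ \mathbf r\beta^{-1}\ }KO_{j-2}\xrightarrow{\ \eta\ }KO_{j-1}\to\cdots,$$
and the following relations hold:
$$\alpha_*\mathbf c=\mathbf c,\qquad\mathbf c\mathbf r=1+\alpha_*,\qquad\mathbf r\beta\mathbf c=\eta^2 .$$

We also use two forms of periodicity. Up to sign, both complexify to powers of $\beta$.

- Let $\mathbb R^{p,q}$ be the sum of $p$ trivial and $q$ sign representations. The $K_0$-group of the real C\*-algebra of equivariant functions in $C_0(\mathbb R^{p,q},D)$ is isomorphic to $KO_{p-q}$.
- The $K_0$-group of $B\otimes_{\mathbb R}\mathbb H$ is isomorphic to $KO_{-4}$.

The next lemma is a standard consequence of the exact sequence, compare [Bou90].

**Lemma A.1.** *Suppose that $K_1=M\oplus\alpha_*M$ for a subgroup $M$. If $j$ is even and $x\in K_j$ is fixed by $\alpha_*$, then $x\in\mathbf c(KO_j)+\beta^2\mathbf c(KO_{j-4})$.*

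*Proof.* The class $y=\mathbf r\beta^{-1}x$ satisfies $\mathbf cy=(1+\alpha_*)\beta^{-1}x=0$. So $y=\eta y_1$ for some $y_1\in KO_{j-3}$.

By Bott periodicity the hypothesis holds in every odd degree. Hence the invariant class $\mathbf cy_1$ has the form $(1+\alpha_*)z=\mathbf c\mathbf rz$. By exactness, $y_1-\mathbf rz=\eta y_2$ for some $y_2\in KO_{j-4}$, and $\eta\mathbf r=0$. Therefore $y=\eta^2y_2=\mathbf r\beta\mathbf cy_2$. This says that $x-\beta^2\mathbf cy_2$ lies in the kernel of $\mathbf r\beta^{-1}$, which is the image of $\mathbf c$. ∎

Taking $j=0$ and $j=2$, and using the two forms of periodicity, we obtain the statement needed in Section 5.

**Corollary A.2.** *Under the same hypothesis the following hold.*

1. *Every invariant class in $K_0$ is the sum of a class which is Real for $B$ and a class which is Real for $B\otimes_{\mathbb R}\mathbb H$.*
2. *Every invariant class in $K_2$ is a sum $x^0+x^1$ of invariant classes, where $x^\delta$ is a Real family over $S^2_\delta$.*
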